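\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,linktocpage=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\dom}{\mathcal D}
\newcommand{\obs}{\mathcal O}
\newcommand{\billiards}{\mathbf B}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{e^{\perp}}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmrig}{Theorem}
\theoremstyle{definition}
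\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral determination without symmetries]{Marked Length Spectral determination of analytic open dispersing billiards without symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study billiards in the complement of at least three strongly convex analytic obstacles of the plane, under the non-eclipse condition. We prove that every such table is determined up to isometry by its Marked Length Spectrum. Neither symmetry nor genericity is assumed, which answers two questions of De Simoi, Kaloshin and Leguil. The proof continues the Birkhoff Normal Form of each period two orbit to a global family of holomorphic annuli in the space of complex lines.
\end{abstract}

\maketitle
\tableofcontents

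\section*{Introduction}

A particle that moves among finitely many convex obstacles of the plane, and is reflected elastically by them, usually escapes to infinity. Suppose that there are at least three obstacles, that they have positive curvature, and that none of them meets the convex hull of two others. Then the trajectories that never escape form a hyperbolic Cantor set, and each one is identified by the sequence of obstacles that it hits~\cite{Mor}. The \emph{Marked Length Spectrum} assigns to each periodic sequence the length of the corresponding closed trajectory. One asks whether it determines the table. For smooth obstacles it does not, because some arcs of the boundary are never visited by a closed trajectory. The natural class for the problem is therefore that of analytic obstacles.

In this article we solve the problem in that class: two analytic tables with the same Marked Length Spectrum are isometric. We first recall what is known about this question and its relatives.

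\medskip
\textbf{Convex domains and resonances.}
Inverse problems for lengths of periodic orbits are the dynamical counterpart of Kac's question~\cite{K} about the Laplace Spectrum. Many of the results for billiards require a symmetry. Colin de Verdi\`ere~\cite{CdV} treated analytic convex domains with two axes of symmetry, by means of the Birkhoff Normal Form of a period two orbit. De Simoi, Kaloshin and Wei~\cite{DKW} proved that axially symmetric domains near a circle have no non-trivial isospectral deformations within that class. Zelditch~\cite{Z} recovered a mirror symmetric pair of analytic obstacles from its resonances.

\medskip
\textbf{Hyperbolic geodesic flows and Sinai billiards.}
Otal~\cite{Ot} and Croke~\cite{Cr} proved that a negatively curved closed surface is determined by its Marked Length Spectrum. Guillarmou, Lefeuvre and Paternain~\cite{GLP} extended this to Anosov surfaces. Finamore and Leguil~\cite{FiL} adapted Otal's argument to Sinai billiards with finite horizon, for a spectrum enriched by closed curves that glide along the scatterers. In all these settings the periodic data reach a set of full Liouville measure. For open billiards they only reach a set of measure zero. The escaping trajectories, which fill the rest of the phase space, determine the obstacles through their travelling times~\cite{NS}, but those times are not part of our data.

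\medskip
\textbf{Open dispersing billiards.}
The problem considered here was raised in~\cite{BDKL}. De Simoi, Kaloshin and Leguil~\cite{DKL} solved it for tables in which two of the obstacles are mirror images of each other, and are also symmetric about their common normal. Their theorem compares two tables of this kind, and both must satisfy an open and dense condition: the first Birkhoff invariant of the period two orbit must not vanish. They asked whether each of the two symmetries can be removed~\cite[Questions 1 and 2]{DKL}.

Two results without symmetry were obtained later. Florio and Leguil~\cite{FlL} showed that tables with the same Marked Length Spectrum have billiard maps that are smoothly conjugate on the trapped set, in the sense of Whitney. Osterman~\cite{Os} showed that for three analytic obstacles the maps are analytically conjugate near a homoclinic orbit. He deduced that the spectrum determines the third obstacle when the other two are given. What remained was to pass from a conjugacy to an isometry. The normal form of a period two orbit cannot do this, since it does not determine a non-symmetric pair of obstacles.

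\medskip
\textbf{Complex rays and holomorphic curves.}
Our approach is to continue the conjugacy far into the space of complex lines. Several of its ingredients come from other subjects. The complex solutions of the eikonal equation that describe the shadow side of a caustic, and the degenerate elliptic equation satisfied by their real part, were studied by Magnanini and Talenti~\cite{MT}. The non-real lines that we use make up, away from its zero section and up to a covering, the transport twistor space of the plane in the sense of Bohr and Paternain~\cite{BP}. Bohr, Monard and Paternain~\cite{BMP} proved that biholomorphisms between such spaces are rigid, for simple and for Anosov surfaces. Families of holomorphic curves with totally real boundary were applied to a problem about geodesics by LeBrun and Mason~\cite{LM}, and our compactness argument is an instance of Gromov's~\cite{Gr}. As in~\cite{GLP}, we recover a conformal structure first and the metric last. We use no theorem from these papers; everything that we need about holomorphic curves is proved below.

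\section{Definitions and statement of the main results}\label{sec:def}

For $\theta\in\C$ we put $e(\theta)=(\cos\theta,\sin\theta)$ and $\ep(\theta)=(-\sin\theta,\cos\theta)$. The dot product is extended bilinearly to $\C^2$, and $\ii$ denotes the imaginary unit.

An \emph{obstacle} is a compact convex subset of $\R^2$ bounded by a real analytic curve of positive curvature. For $m\ge3$, let $\billiards(m)$ be the set of tables $\dom=\R^2\setminus\bigcup_{i=1}^m\obs_i$ whose obstacles satisfy the following condition.

\medskip\noindent
\textsc{Non-eclipse condition:} no obstacle meets the convex hull of two other ones.

\medskip\noindent
In particular the obstacles are disjoint, and no line meets three of them.

Let $\Upsilon_i(\vt)$ be the point of $\partial\obs_i$ with outer normal $e(\vt)$. Then $\Upsilon_i'=\rho_i\ep$, where $\rho_i>0$ is the radius of curvature. For $\vt\in\R$ and $|\vp|<\pi/2$, the \emph{collision} $(\vt,\vp)$ on $\obs_i$ is the vector $e(\vt+\vp)$ based at $\Upsilon_i(\vt)$. We always work with real lifts of the angles. The billiard map $\mathcal F$ preserves the form $\rho_i\cos\vp\,d\vt\wedge d\vp$, and it is conjugated to its inverse by $\mathcal I(\vt,\vp)=(\vt,-\vp)$.

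A word in the letters $1,\dots,m$ is \emph{admissible} if consecutive letters are distinct; finite words are read cyclically. Each finite admissible word $\varsigma$ is the itinerary of exactly one periodic orbit.

\begin{defi}
The \emph{Marked Length Spectrum} $\mathcal{MLS}(\dom)$ is the function that maps each finite admissible word $\varsigma$ to the length $\mathcal L(\varsigma)$ of its periodic orbit. The \emph{Length Spectrum} is the set of values of this function.
\end{defi}

\subsection{Spectral determination}
Objects attached to a second table $\wt\dom$ carry a tilde.

\begin{mainthm}
Let $m\ge3$ and $\dom,\wt\dom\in\billiards(m)$. If $\mathcal{MLS}(\dom)=\mathcal{MLS}(\wt\dom)$, then there is an isometry of the plane that maps $\obs_i$ onto $\wt\obs_i$ for every $i$.

It is enough to assume that, for all distinct $i,j,k$ and all sufficiently large $n,n'$,
\begin{equation}\label{eq:hyp}
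\mathcal L\big((ij)^n(ik)^{n'}\big)=\wt{\mathcal L}\big((ij)^n(ik)^{n'}\big).
\end{equation}
\end{mainthm}

\begin{remark}
The statement fails for $m=2$, since there is then a single primitive periodic orbit. It also fails for $C^\infty$ obstacles, which can be perturbed along the arcs that they share with the boundary of the convex hull of $\bigcup_i\obs_i$.
\end{remark}

\begin{remark}\label{rem:three}
It suffices to treat the case $m=3$. Indeed, that case gives an isometry $g_{ijk}$ for each triple of obstacles. It follows that the centroids of the obstacles have the same mutual distances in the two tables, so one isometry $g$ matches all the centroids. No three centroids are collinear, hence $g_{ijk}=g$ for every triple.
\end{remark}

The Main Theorem has the usual consequence for the unmarked spectrum.

\begin{thmrig}
Let $(\dom_t)_{t\in[0,1]}$ be a family in $\billiards(m)$ whose obstacles vary continuously in the Hausdorff metric. If all the $\dom_t$ have the same Length Spectrum, then they are all isometric.
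\end{thmrig}

Indeed, $\mathcal L_t(\varsigma)$ is the least perimeter of a polygon whose vertices lie in the obstacles listed by $\varsigma$. It is a continuous function of $t$ with values in a countable set, so it is constant.

\subsection{Idea of the proof}
Consider two obstacles and their period two orbit. In Birkhoff coordinates $(\xi,\eta)$ the product $c=\xi\eta$, which we call the \emph{action}, is invariant. For small $c>0$, the complex curve $\{\xi\eta=c\}$ contains an annulus of complex lines with a special boundary. Each line of one boundary circle passes through a \emph{real} point of the first obstacle, at a purely imaginary angle with the normal, and the other circle is related in the same way to the second obstacle. This boundary condition only involves the real table, so the complex singularities of the obstacles are no obstruction. We prove that the family of annuli continues analytically to all $c>0$.

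A line with non-real direction has exactly one real point. Half of each annulus is mapped in this way onto a quadrilateral, bounded by two arcs of the obstacles and by two caustics. As $c$ grows, the quadrilateral winds around the obstacles, inside a fixed flat surface $\Sigma$ spread over the plane. It carries a complex solution of the eikonal equation. After rescaling, this solution converges as $c\to\infty$ to the conformal map of $\Sigma$ onto a strip.

With three obstacles there are three families of annuli, and two of them end on each obstacle. The spectrum determines how these two are glued when the actions are small. By analytic continuation it determines the gluing for all actions. In the limit we obtain three conformal maps between the surfaces of the two tables, and they agree along the obstacles. A priori these maps could degenerate by sliding to infinity along the boundary. But such a sliding would turn any two obstacles in opposite directions, which is impossible for three. Finally, the non-eclipse condition lets us assemble the three maps into an injective entire function. This function is affine, and the length of a period two orbit fixes its scale.

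\subsection{Organization of the paper}
The proof consists of the following steps.
\begin{description}
\item[Step 1] Birkhoff coordinates in the space of lines (Section~\ref{sec:bnf}).
\item[Step 2] Spectral determination of the normal forms and of their gluing, for small actions (Section~\ref{sec:mls}).
\item[Step 3] Geometry of the annuli and a priori estimates (Section~\ref{sec:annuli}).
\item[Step 4] Existence of the annuli for all actions, and their limit (Section~\ref{sec:global}).
\item[Step 5] Continuation of the gluing to all actions (Section~\ref{sec:gluing}).
\item[Step 6] Construction of the isometry (Section~\ref{sec:geom}).
\end{description}
Steps 1 and 2 are variants of arguments from~\cite{DKL,Os}. Steps 3 and 4 concern a single pair of obstacles and do not involve the spectrum.

\subsection{Previous results}\label{sec:prev}
We use the following standard facts; see~\cite{Mor} and~\cite[Chapter 4]{CM} for the first two.

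\smallskip\noindent
\textbf{(P1)} Each bi-infinite admissible word is the itinerary of exactly one orbit, and this orbit has no tangential collision. An orbit whose itinerary ends with $ijij\dots$ converges to the periodic orbit $(ij)$.

\smallskip\noindent
\textbf{(P2)} The cone $\{d\vp/d\vt<-1\}$, which describes converging beams, is invariant under $D\mathcal F^{-1}$. The points of $(ij)$ are hyperbolic fixed points of $\mathcal F^2$ with positive eigenvalues, and their stable directions lie in this cone.

\smallskip\noindent
\textbf{(P3)} (Moser~\cite{Mos}; see also~\cite[Section 2]{Os}.) Near a hyperbolic fixed point with positive eigenvalues, a real analytic symplectic map of the plane is conjugate, by a real analytic symplectic map, to
\[
N_\Delta(\xi,\eta)=\big(\Delta(\xi\eta)\,\xi,\ \Delta(\xi\eta)^{-1}\eta\big),\qquad 0<\Delta(0)<1,
\]
with $\Delta$ analytic. The analytic symplectic germs at $0$ that commute with $N_\Delta$ are the maps $N_\delta$ with $\delta$ analytic and $\delta(0)\ne0$.

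\section{The Birkhoff Normal Form in the space of lines}\label{sec:bnf}

In this section we consider one ordered pair of obstacles $(\obs_1,\obs_2)$, at distance $\ell$ from each other. Whenever a single pair is considered, we choose coordinates so that the orbit $(12)$ is the segment $[-\ell/2,\ell/2]\times\{0\}$, with $\obs_1$ on the left. We put
\[
\gamma_1(\vt)=\Upsilon_1(\vt),\qquad \gamma_2(\vt)=\Upsilon_2(\vt+\pi),
\]
so that $\gamma_j'=r_j\ep$ with $r_1>0>r_2$.

\subsection{Real and complex lines}
A point $(\theta,p)\in\C^2$ represents the line $\{x: x\cdot\ep(\theta)=p\}$, directed by $e(\theta)$. Let $\omega=dp\wedge d\theta$ and
\[
\Lambda_j(\vt,\vp)=\big(\vt+\vp,\ \gamma_j(\vt)\cdot\ep(\vt+\vp)\big).
\]
Differentiating the second component, we get
\begin{equation}\label{eq:Lambda}
dp+\big(\gamma_j\cdot e(\theta)\big)\,d\theta=r_j\cos\vp\,d\vt,\qquad \Lambda_j^*\omega=r_j\cos\vp\,d\vt\wedge d\vp .
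\end{equation}
The map $\Lambda_j$ is a diffeomorphism from $\R\times(-\frac\pi2,\frac\pi2)$ onto the set of real lines that cross the interior of $\obs_j$. It is also a biholomorphism from a neighborhood of $\R\times\ii\R$ onto a neighborhood of the surface
\[
Y_j:=\Lambda_j(\R\times\ii\R)=\{(\theta,P_j(\theta)):\theta\in\C\},\qquad P_j(\theta):=\gamma_j(\Re\theta)\cdot\ep(\theta).
\]
Writing $\theta=\vt+\ii\tau$ on $Y_j$, we have
\begin{equation}\label{eq:omegaY}
\omega|_{Y_j}=\ii\,r_j(\vt)\cosh\tau\,d\vt\wedge d\tau .
\end{equation}

The involution $\sigma_j=\Lambda_j\circ\mathcal I\circ\Lambda_j^{-1}$ is real analytic on the real lines that cross the interior of $\obs_j$, and holomorphic near $Y_j$. Near $Y_j$, the equation $\sigma_j(u)=\bar u$ defines $Y_j$. In the chart $\Lambda_1$, the map $\mathcal F^2$ near the orbit $(12)$ is $\sigma_1\circ\sigma_2$.

\subsection{Canonical Birkhoff coordinates}
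Charts adapted to the time reversal are constructed in~\cite[Section 2]{DKL} and~\cite[Section 2]{Os}. We need the following version.

\begin{lemma}\label{lem:chart}
There are unique real analytic germs $\mathcal B\colon(\R^2,0)\to(\R^2,0)$ and $L\colon(\R,0)\to(0,\infty)$ such that $\mathcal B^*\omega=d\xi\wedge d\eta$,
\[
\sigma_1\mathcal B(\xi,\eta)=\mathcal B(\eta,\xi),\qquad
\sigma_2\mathcal B(\xi,\eta)=\mathcal B\big(e^{2L(\xi\eta)}\eta,\ e^{-2L(\xi\eta)}\xi\big),
\]
and, for some $0<\kappa_1<\kappa_2$,
\begin{equation}\label{eq:linear}
\Lambda_1^{-1}\mathcal B(\xi,\eta)=\big(-\kappa_1(\xi+\eta),\ \kappa_2(\xi-\eta)\big)+O(\xi^2+\eta^2).
\end{equation}
\end{lemma}

\begin{proof}
By (P3) there is a chart in which $\sigma_1\sigma_2=N_\Delta$; write $\Delta=e^{-2L}$. By (P2), the stable and unstable directions are spanned by vectors $(-\kappa_1,\kappa_2)$ and $(-\kappa_1,-\kappa_2)$ with $0<\kappa_1<\kappa_2$. They form a positive basis, so we obtain~\eqref{eq:linear} after composing with a linear map $N_\delta$.

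In this chart, the composition of $\sigma_1$ with $(\xi,\eta)\mapsto(\eta,\xi)$ is symplectic, is tangent to the identity, and commutes with $N_\Delta$. Thus $\sigma_1(\xi,\eta)=N_\delta(\eta,\xi)$ with $\delta(0)=1$. Composing the chart with $N_{\sqrt\delta}$ gives $\mathcal B$. Two charts as in the statement differ by a map $N_\delta$ with $\delta=1/\delta$ and $\delta(0)>0$, so they coincide.
\end{proof}

For small $c>0$ we set
\begin{equation}\label{eq:Phi}
\Phi(c,w)=\mathcal B\big(\sqrt c\,e^{w},\sqrt c\,e^{-w}\big),\qquad T(c)=\ell+\int_0^cL .
\end{equation}
This is defined for $w\in\C/2\pi\ii\Z$ in a neighborhood of $\{0\le\Re w\le L(c)\}$, and
\begin{equation}\label{eq:Phi-rel}
\Phi^*\omega=dw\wedge dc,\qquad \Phi(c,-w)=\sigma_1\Phi(c,w),\qquad \Phi(c,2L(c)-w)=\sigma_2\Phi(c,w).
\end{equation}

When several pairs are present, we add the indices $ij$ to the objects attached to $(\obs_i,\obs_j)$. We then use fixed coordinates in the plane, and we center $\mathcal B_{ij}$ at a chosen lift $\vt_{ij}$ of the direction of the orbit $(ij)$ as it leaves $\obs_i$. The uniqueness in Lemma~\ref{lem:chart} gives
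\begin{equation}\label{eq:reverse}
L_{ji}=L_{ij},\qquad \Phi_{ji}(c,w)=\iota\,\Phi_{ij}\big(c,L_{ij}(c)+\ii\pi-w\big),
\end{equation}
where $\iota(\theta,p)=(\theta+\vt_{ji}-\vt_{ij},-p)$ reverses the direction of a line.

\section{Marked Length Spectrum and Birkhoff data}\label{sec:mls}

Let $\dom\in\billiards(3)$. Since no line meets the three obstacles, all triangles $q_1q_2q_3$ with $q_i\in\obs_i$ have the same orientation. After a reflection, we may and do assume that it is counterclockwise, for every table that we consider. What we say about $\obs_1$ applies to $\obs_2$ and $\obs_3$ after a cyclic permutation of the indices.

\subsection{A heteroclinic point}\label{sec:hetero}
Let $z_*=(\vt_*,\vp_*)$ be the collision on $\obs_1$ with past $\dots1313$ and future $2121\dots$. The rays from $\Upsilon_1(\vt_*)$ with directions $\vt_*+\vp_*$ and $\vt_*-\vp_*$ hit $\obs_2$ and $\obs_3$ respectively. Hence $\vp_*<0$, by our choice of orientation. For $z$ near $z_*$ we write $z_2=z$ and $z_3=\mathcal Iz$.

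For $k$ large, $\mathcal F^{2k}z_*$ is joined to the periodic point by an arc of the local stable manifold. This arc can be pulled back $2k$ times. Indeed, by (P2), at each step its time reversal is a diverging beam. The two extreme rays of this beam cross the next obstacle, and by convexity so do all the others. Therefore the formula $\mathcal C_2=\mathcal F^{-2k}\circ\mathcal C_2\circ N_\Delta^k$ extends the chart $\mathcal C_2:=\Lambda_1^{-1}\mathcal B_{12}$ to a thin rectangle $U_2$ around a segment from $(0,0)$ to $(\xi_2^*,0)$, with $\mathcal C_2(\xi^*_2,0)=z_*$. In the same way, $\mathcal C_3:=\Lambda_1^{-1}\mathcal B_{13}$ extends to a rectangle $U_3$, with $\mathcal C_3(\xi_3^*,0)=\mathcal Iz_*$.

We choose the lifts $\vt_{12}$ and $\vt_{13}$ so that both charts reach the same lift $\vt_*$. By (P2) and~\eqref{eq:linear},
\[
\xi_2^*<0<\xi_3^*,\qquad \vt_{12}<\vt_*<\vt_{13}.
\]
For $z$ near $z_*$, let $(\xi_j,\eta_j)$ be the point near $(\xi_j^*,0)$ with $\mathcal C_j(\xi_j,\eta_j)=z_j$, and let $c_j=\xi_j\eta_j$. The curves $\{c_2=0\}$ and $\{c_3=0\}$ have slopes of opposite signs, so $(c_2,c_3)$ are analytic coordinates centered at $z_*$. For small $c_2,c_3>0$ we define the \emph{gluing functions}
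\begin{equation}\label{eq:aj}
a_j(c_2,c_3)=\log|\xi_j|-\tfrac12\log c_j,\qquad j=2,3.
\end{equation}
In the variables of~\eqref{eq:Phi}, the point $z_2$ has $w=a_2+\ii\pi$, and the point $z_3$ has $w=a_3$.

\subsection{A variational formula for the lengths}

\begin{lemma}\label{lem:action}
There is an analytic function $M$ near $0\in\R^2$ such that $\partial_{c_j}M=-\log|\xi_j|$, with the following property. For all large $n_2,n_3$, the function
\begin{equation}\label{eq:A}
\mathcal A(c_2,c_3)=M(c_2,c_3)+\sum_{j=2,3}\Big(n_jT_{1j}(c_j)+\tfrac12(c_j\log c_j-c_j)\Big)
\end{equation}
has a unique critical point in a fixed square $(0,\epsilon)^2$. Its critical value is equal to $\frac12\mathcal L((12)^{n_2}(13)^{n_3})$. Moreover, the critical point satisfies
\begin{equation}\label{eq:box}
e^{-Kn_j}\le c_j\le e^{-n_j/K}
\end{equation}
for a constant $K$ that does not depend on $n_2,n_3$.
\end{lemma}

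\begin{proof}
Let $\lambda=\rho_1\sin\vp\,d\vt$. Since $\mathcal C_j^*d\lambda=d\eta\wedge d\xi$, we have $\mathcal C_j^*\lambda=\eta\,d\xi-dH_j$ for an analytic function $H_j$ on $U_j$ with $H_j(0)=0$. Where $\xi\ne0$, and with $c=\xi\eta$,
\begin{equation}\label{eq:dH}
d\big(H_j-c\log|\xi|\big)=-\mathcal C_j^*\lambda-\log|\xi|\,dc.
\end{equation}
Put $M=\sum_j\big(H_j(\xi_j,\eta_j)-c_j\log|\xi_j|\big)$. As $\mathcal I^*\lambda=-\lambda$, we get $dM=-\sum_j\log|\xi_j|\,dc_j$.

The critical points of $\mathcal A$ are the solutions of
\[
c_j=\exp\big(-2n_jL_{1j}(c_j)-2\,\partial_{c_j}M(c_2,c_3)\big),\qquad j=2,3.
\]
For large $n_2,n_3$ the right hand side is a contraction of $[0,\epsilon]^2$ into its interior. This gives existence, uniqueness and~\eqref{eq:box}.

The equations say that $\xi_j=e^{2n_jL_{1j}(c_j)}\eta_j$. By Lemma~\ref{lem:chart}, the trajectory of $z_j$ then alternates between $\obs_j$ and $\obs_1$, and its $n_j$-th collision is perpendicular. After that it retraces its path. So $z$ belongs to the periodic orbit $(12)^{n_2}(13)^{n_3}$, and the length of this orbit is $2(l_2+l_3)$, where $l_j$ is the length of the first $n_j$ segments issued from $z_j$.

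To compute $l_j$, we move the initial point along the curve $|\xi|=\sqrt c\,e^{n_jL_{1j}(c)}$, $\xi\eta=c$, for $0<c\le c_j$. Since $n_jc_j$ is small, $|\xi|$ is increasing on this curve, which therefore stays in $U_j$. The last collision remains perpendicular, so the first variation of length is $dl_j=-\mathcal C_j^*\lambda$. By~\eqref{eq:dH},
\[
dl_j=d\big(H_j-c\log|\xi|\big)+\big(n_jL_{1j}(c)+\tfrac12\log c\big)\,dc .
\]
As $c\to0$, the length tends to $n_jT_{1j}(0)$. Integrating and summing over $j$, we find $l_2+l_3=\mathcal A(c_2,c_3)$.
\end{proof}

The next statement is the analogue, for a heteroclinic cycle, of the conjugacy theorem of Osterman~\cite{Os}; compare also~\cite{FlL}.

\begin{prop}\label{prop:local}
Suppose that $\dom,\wt\dom\in\billiards(3)$ satisfy~\eqref{eq:hyp}. Then, for $j=2,3$, we have $T_{1j}=\wt T_{1j}$ near $0$, and $a_j=\wt a_j$ for all small $c_2,c_3>0$.
\end{prop}

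\begin{proof}
Put $D_j=\wt T_{1j}-T_{1j}$ and $D=\wt M-M$. For $t\in[0,1]$, the function $(1-t)\mathcal A+t\wt{\mathcal A}$ has the form~\eqref{eq:A}. The contraction argument gives it a critical point, which depends smoothly on $t$ and satisfies~\eqref{eq:box} with a uniform $K$. The critical values at $t=0$ and $t=1$ are equal. By Rolle's theorem, for all large $n_2,n_3$ there is a point in the box~\eqref{eq:box} at which
\begin{equation}\label{eq:rolle}
n_2D_2(c_2)+n_3D_3(c_3)+D(c_2,c_3)=0 .
\end{equation}

Fix $n_2$ and let $n_3\to\infty$. Dividing by $n_3$, we see that $D_3(0)=0$, and so $n_3D_3(c_3)\to0$. In the limit we find $c_2\in[e^{-Kn_2},e^{-n_2/K}]$ with $n_2D_2(c_2)+D(c_2,0)=0$. Suppose that $D_2\not\equiv0$. Then the meromorphic germ $-D(\cdot,0)/D_2$ takes the value $n_2$ at this point, for every large $n_2$. This is impossible, because a meromorphic germ is either bounded or at least of order $1/c_2\ge e^{n_2/K}$. Hence $D_2\equiv0$, and likewise $D_3\equiv0$.

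Suppose now that $D\not\equiv0$, and write $D=c_2^kD^*$ with $D^*(0,\cdot)\not\equiv0$. By~\eqref{eq:rolle}, $D^*$ vanishes somewhere in each box. Letting $n_2\to\infty$, we see that $D^*(0,\cdot)$ has a zero in $[e^{-Kn_3},e^{-n_3/K}]$ for every large $n_3$. This is a contradiction. So $M=\wt M$, and $a_j=-\partial_{c_j}M-\frac12\log c_j$ is the same for the two tables.
\end{proof}

\section{Holomorphic annuli between two obstacles}\label{sec:annuli}

We return to a single pair of obstacles. Write $w=a+\ii b$, and for $L>0$ let
\[
C_L=\{0\le a\le L\}/2\pi\ii\Z,\qquad R=\{0\le a\le L,\ 0\le b\le\pi\}.
\]
The vertical sides of $R$ are $\partial_1R=\{a=0\}$ and $\partial_2R=\{a=L\}$. Its horizontal sides are $\partial^-R=\{b=0\}$ and $\partial^+R=\{b=\pi\}$.

\begin{defi}
An \emph{annulus} of modulus $L$ is a continuous map $u=(\theta,p)\colon C_L\to\C^2$, holomorphic in the interior, such that
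\[
u(\bar w)=\overline{u(w)},\qquad u(\{a=0\})\subset Y_1,\qquad u(\{a=L\})\subset Y_2 .
\]
Its \emph{action} is the real number $c=\frac1{2\pi\ii}\oint\theta\,dp$, the integral being taken over a circle $a=\text{const}$ in the direction of increasing $b$. Write $\theta=\vt+\ii\tau$. The annulus is \emph{positive} if $c>0$ and $\tau/\sin b>0$ on $C_L$.
\end{defi}

Every annulus extends holomorphically to a neighborhood of $C_L$, by the reflections
\begin{equation}\label{eq:reflect}
u(-w)=\sigma_1u(w),\qquad u(2L-w)=\sigma_2u(w).
\end{equation}
Indeed, these identities hold on the respective boundary circles. Since $\tau$ is odd in $b$, the quotient $\tau/\sin b$ is real analytic on $C_L$. Its positivity means that $\tau>0$ for $0<b<\pi$ and that $\theta_w\neq0$ on $\partial^\pm R$.

For small $c>0$, the map $\Phi(c,\cdot)$ of~\eqref{eq:Phi} is an annulus of modulus $L(c)$, by~\eqref{eq:Phi-rel}. Its action is $\frac1{2\pi\ii}\oint\eta\,d\xi=c$. It is positive, because~\eqref{eq:linear} gives
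\[
\tau/\sin b=\sqrt c\,\big((\kappa_2-\kappa_1)e^a+(\kappa_2+\kappa_1)e^{-a}\big)+O(c).
\]

\subsection{The eikonal of a positive annulus}
Let $u$ be a positive annulus. We have
\[
e(\theta)=\cosh\tau\,e(\vt)+\ii\sinh\tau\,\ep(\vt),\qquad \ep(\theta)=\cosh\tau\,\ep(\vt)-\ii\sinh\tau\,e(\vt).
\]
Hence the line $u(w)$ passes through the real point
\[
x(w)=-\frac{\Im p}{\sinh\tau}\,e(\vt)+\frac{\Re p}{\cosh\tau}\,\ep(\vt).
\]
The map $x$ is real analytic on $C_L$ and even in $b$, and $x=\gamma_j(\vt)$ on $\partial_jR$. We define the \emph{eikonal} of $u$ by
\[
S=\alpha+\ii\beta:=x\cdot e(\theta)-\int_0^wp\,d\theta+\text{const},\qquad S(0)=0.
\]
Its real part $\alpha$ is even and $2\pi$-periodic in $b$. Since $p=x\cdot\ep(\theta)$, we have $dS=e(\theta)\cdot dx$, that is,
\begin{equation}\label{eq:dS}
d\alpha=\cosh\tau\;e(\vt)\cdot dx,\qquad d\beta=\sinh\tau\;\ep(\vt)\cdot dx .
\end{equation}
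It follows that $\alpha=0$ on $\partial_1R$, and that $\alpha$ is equal to a constant $T$ on $\partial_2R$. We shall see in Theorem~\ref{thm:global} that this agrees with the notation of~\eqref{eq:Phi}. Similarly $\beta=0$ on $\partial^-R$, while on $\partial^+R$
\begin{equation}\label{eq:flux}
\beta=-\Im\int_0^{\ii\pi}p\,d\theta=\pi c .
\end{equation}

\begin{lemma}\label{lem:eikonal}
For a positive annulus, the following hold.
\begin{enumerate}
\item $\beta_b=\tanh^2\!\tau\,\alpha_a$ and $\beta_a=-\tanh^2\!\tau\,\alpha_b$. Moreover $T>0$ and
\begin{equation}\label{eq:energy}
\iint_R\tanh^2\!\tau\,(\alpha_a^2+\alpha_b^2)\,da\,db=\pi cT .
\end{equation}
\item $0\le\alpha\le T$, the function $\alpha$ has no critical point, and $\alpha_a>0$ on $\partial R$.
\item The map $u$ is an immersion, and $r_j\vt_b>0$ on $\partial_jR$ for $0<b<\pi$.
\item In the coordinates $(a,-\cos b)$, the map $x\colon R\to\R^2$ is an orientation preserving analytic immersion. On $\partial^\pm R$ we have $x_a=\alpha_a\,e(\vt)$ and $\mp\vt_a>0$.
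\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $\ep(\theta)\cdot dx=dp+(x\cdot e(\theta))\,d\theta$ is a multiple of $dw$. By~\eqref{eq:dS}, its product with $\ii\tanh\tau$ is $\tanh^2\!\tau\,d\alpha+\ii\,d\beta$. This gives the two equations. The left side of~\eqref{eq:energy} is then $\iint_Rd\alpha\wedge d\beta$, which equals $\pi cT$ by Stokes' formula. It is positive because $\beta$ is not constant.

(2) Let $q=\tanh\tau/\sin b>0$. Regard $b$ as the polar angle on the round sphere $\mathbb S^3$, whose volume element is proportional to $\sin^2b$. Then $\alpha$ and $q$ are smooth functions on $[0,L]\times\mathbb S^3$, and (1) says that $\dv(q^2\nabla\alpha)=0$ there. The maximum principle gives $0\le\alpha\le T$, and Hopf's lemma gives $\alpha_a>0$ on both boundary circles of $C_L$.

Let $w_0\in C_L$ be a critical point of $\alpha$. Let $P$ be the first non-zero homogeneous term of $\alpha-\alpha(w_0)$ at $w_0$, and $k\ge2$ its degree. If $\sin b_0\ne0$, the equation shows that $P$ is harmonic. If $\sin b_0=0$, it shows that $(b-b_0)P$ is harmonic. In both cases $P$ is a product of $k$ distinct real linear factors. So $w_0$ is an isolated zero of $(\alpha_a,\alpha_b)$, of index $1-k<0$. But the sum of the indices on $C_L$ is zero, as $\alpha_a>0$ on its boundary. Hence there is no critical point. On $\partial^\pm R$ we have $\alpha_b=0$, and so $\alpha_a>0$.

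(3) and (4) Since $x$ is even and periodic in $b$, it is an analytic function of $(a,-\cos b)$. By~\eqref{eq:dS} and (1), its Jacobian in these coordinates is $q\,(\alpha_a^2+\alpha_b^2)/\cosh^2\tau>0$. In particular $dp+(x\cdot e(\theta))\,d\theta\ne0$ for $0<b<\pi$. Together with $\theta_w\ne0$ on $\partial^\pm R$, this shows that $u$ is an immersion. On $\partial_jR$ we have $r_j\vt_b\sinh\tau=\beta_b=\tanh^2\!\tau\,\alpha_a$. Finally, $\ep(\vt)\cdot x_a=-\alpha_b\tanh\tau/\cosh\tau$ vanishes on $\partial^\pm R$, and there $\vt_a=\tau_b$ has the stated sign.
\end{proof}

Let $\Omega$ be the rectangle $R$ with the flat metric induced by $x$. It is a quadrilateral with right angles. Its vertical sides run along the obstacles, with $\Omega$ on their exterior side. Its horizontal sides, which we call the \emph{caustics}, are strictly convex and have length $T$. In particular $T\ge\ell$. In Euclidean coordinates on $\Omega$, equation~\eqref{eq:dS} reads $\nabla\alpha=\cosh\tau\,e(\vt)$ and $\nabla\beta=\sinh\tau\,\ep(\vt)$. Therefore, in the interior of $\Omega$,
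\begin{equation}\label{eq:Q}
Q\alpha=0,\qquad\text{where } Q\psi:=\dv J(\nabla\psi),\quad J(v):=\sqrt{1-|v|^{-2}}\;v .
\end{equation}
For $|v|>1$ the matrix $DJ(v)$ is symmetric and positive definite. It tends to the identity as $|v|\to\infty$.

\subsection{A flat surface containing all the quadrilaterals}\label{sec:Sigma}
The map $x$ need not be injective, and its image may overlap the obstacles. We now construct a surface in which $\Omega$ is embedded. Identify the plane of the table with $\C$, with coordinate $z$.

Let $E_j$ be the universal cover of $\C\setminus\operatorname{int}\obs_j$. Its boundary is parametrized by $\vt\in\R$ through $\gamma_j$, and $E_j$ is foliated by the half-lines normal to the boundary. The normal at $\vt=0$ in $E_1$ enters one lift of the half-plane $\{\Re z>0\}$. Let $\Sigma_1$ be the complement of that lift in $E_1$, and define $\Sigma_2\subset E_2$ in the same way with $\{\Re z<0\}$. Let $\Sigma$ be obtained by gluing $\Sigma_1$ to $\Sigma_2$ along the lifts of the imaginary axis that bound them. We call the resulting line $V$, and we call $o$ its point over the origin.

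The surface $\Sigma$ is complete, flat, and homeomorphic to a closed strip. It has two boundary curves $\partial_1\Sigma$ and $\partial_2\Sigma$, parametrized by $\vt$, and a locally isometric projection $\Pi\colon\Sigma\to\C$. By completeness, \emph{every path in $\C$ that avoids $\obs_1\cup\obs_2$ after its initial time lifts to $\Sigma$}, starting from any lift of its initial point.

\begin{lemma}\label{lem:strip}
There is a unique conformal diffeomorphism $F\colon\Sigma\to\{0\le\Re\zeta\le1\}$ such that $\Re F=0$ on $\partial_1\Sigma$ and $\Im F(o)=0$.
\end{lemma}

\begin{proof}
Choose $d>0$ such that $-d\in\operatorname{int}\obs_1$ and $d\in\operatorname{int}\obs_2$. Let $\mu=\log(d+z)$ on $\Sigma_1$ and $\mu=\log(d-z)$ on $\Sigma_2$, with the branches that are real at $o$. On each $\Sigma_j$ this is a proper conformal embedding into $\C$, and the two definitions are complex conjugate on $V$. Thus $\log\log(3+|\mu|)$ is a proper, locally Lipschitz function on $\Sigma$ with finite Dirichlet integral.

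The double of $\Sigma$ is conformally equivalent to a ring $\{s_1<|\zeta|<s_2\}$. By the Cauchy--Schwarz inequality along the radii, a function with these properties can only exist if $s_1=0$ and $s_2=\infty$. The symmetry of the double fixes two non-compact curves, so it is the reflection in a line through $0$. Hence $\Sigma$ is a closed half-plane without the origin, and the logarithm maps it to a strip. The normalization makes the map unique.
\end{proof}

Since the boundary is analytic, $F$ extends holomorphically across it, with non-zero derivative.

We next complete the quadrilateral $\Omega$ of a positive annulus. Let $\vt_j^\pm$ be the value of $\vt$ at the corner $\partial_jR\cap\partial^\pm R$. Along the upper caustic we attach the region swept by its outer normal half-lines. Along the two extreme half-lines of this region we attach the parts of $E_1$ and $E_2$ swept by the tangent half-lines
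\[
\gamma_1(\vt)+[0,\infty)\,\ep(\vt),\quad \vt\ge\vt_1^+,\qquad\text{and}\qquad \gamma_2(\vt)+[0,\infty)\,\ep(\vt),\quad \vt\le\vt_2^+ .
\]
We treat the lower caustic in the same way, using $-\ep$. The result is a complete, simply connected flat surface $\widehat\Omega$, with a locally isometric projection to $\C$. Its boundary consists of two curves, parametrized by $\vt\in\R$ through $\gamma_1$ and $\gamma_2$.

Collapse each normal half-line to its foot, and each of the four regions swept by tangents to the adjacent corner. As the caustics are convex, this defines a $1$-Lipschitz retraction $\widehat\Omega\to\Omega$. We extend $S$ to $\widehat\Omega$ by composing it with this retraction.

\begin{lemma}\label{lem:embed}
There is an isometry $\widehat\Omega\to\Sigma$ that commutes with the projections and shifts the parameter on each boundary curve by a multiple of $2\pi$. The two shifts are constant along any analytic family of positive annuli.
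\end{lemma}

\begin{proof}
Take a shortest path in $\Omega$ between the two vertical sides. Because of the retraction, it is also a shortest path between the two boundary curves of $\widehat\Omega$. So it is a straight segment, which leaves both curves along their outer normals. Its projection is therefore the orbit $(12)$.

The imaginary axis misses both obstacles. Hence it lifts to a properly embedded line through the midpoint of this segment. Since $\widehat\Omega$ is simply connected, the line cuts it into two parts $X_1$ and $X_2$. The segment crosses the line once, so each part contains one of the boundary curves.

Glue the half-plane $\{\Re z\ge0\}$ to $X_1$ along the line. We get a complete flat surface $X_1'$ with a single boundary curve. The half-lines normal to this curve can be continued forever in $X_1'$, since their projections do not return to $\obs_1$. They define a local isometry $E_1\to X_1'$, which maps interior to interior and is bijective between the boundaries. By completeness it is a covering, and hence an isometry. Up to a deck transformation of $E_1$, it identifies $\Sigma_1$ with $X_1$. The same applies to $X_2$, and the first assertion follows.

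The shifts are given by the parameters of the endpoints of our segment. By the first assertion, this segment is the only lift of the orbit $(12)$ that joins the two boundary curves. It lies in $\Omega$. It cannot touch the caustics, since they are strictly convex and orthogonal to the vertical sides. Thus it persists, with the same parameters at its endpoints, when the immersion $x$ is slightly perturbed.
\end{proof}

We call a positive annulus \emph{centered} if both shifts vanish. This is the case for $\Phi(c,\cdot)$ with $c$ small, because $\vt$ is then small. For a centered annulus we regard $\Omega$ as a subset of $\Sigma$, and $S$ as a Lipschitz function on $\Sigma$. We have $0\le\alpha\le T$, with $\alpha=0$ on $\partial_1\Sigma$ and $\alpha=T$ on $\partial_2\Sigma$. Outside $\Omega$ we have $|\nabla\alpha|\le1$ and $\nabla\beta=0$.

\subsection{A priori estimates}
In this subsection $u$ is a centered positive annulus.

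\begin{lemma}\label{lem:comparison}
Let $\psi$ be $C^2$ near an interior point $y$ of $\Sigma$, with $|\nabla\psi(y)|>1$. If $Q\psi(y)<0$, then $\alpha-\psi$ has no local maximum at $y$. If $Q\psi(y)>0$, it has no local minimum at $y$.
\end{lemma}

\begin{proof}
If $y$ lies outside $\Omega$ or on a caustic, the pointwise Lipschitz constant of $\alpha$ at $y$ is at most $1$. Then $\alpha-\psi$ has no extremum at $y$. If $y$ is interior to $\Omega$ and is a local maximum, then $\nabla\alpha=\nabla\psi$ and $D^2\alpha\le D^2\psi$ at $y$. By~\eqref{eq:Q}, this gives $Q\psi(y)\ge Q\alpha(y)=0$. Minima are treated in the same way.
\end{proof}

\begin{lemma}\label{lem:C0}
There is a constant $C$, depending only on the obstacles, such that $\cosh\tau\le CT$ on $C_L$. Moreover, for each $T_0$, the maps $u$ with $T\le T_0$ are uniformly bounded, and so are the integrals $\iint_{C_L}|\theta_w|^2\,da\,db$.
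\end{lemma}

\begin{proof}
Let $t$ be the distance to $\partial_1\Sigma$, on the collar $\{t\le\ell/2\}\subset\Sigma_1$. Fix $\kappa>\max1/\rho_1$ and let $A=2Te^{\kappa\ell/2}/\ell$. Define $\psi(t)$ by $\psi(0)=0$ and $\psi'=(1+A^2e^{-2\kappa t})^{1/2}$. Then
\[
\psi'>1,\qquad \psi(\ell/2)\ge T,\qquad Q\psi=Ae^{-\kappa t}\Big(\frac1{\rho_1+t}-\kappa\Big)<0 .
\]
Outside $\Omega$, the function $\alpha-\psi$ increases when we move along a normal towards $\partial_1\Sigma$, where it vanishes. So if its supremum on the collar were positive, it would be attained on the compact set $\Omega\cap\{t\le\ell/2\}$, at a point with $0<t<\ell/2$. This contradicts Lemma~\ref{lem:comparison}. Hence $0\le\alpha\le\psi$, and on $\partial_1R$ we get $\cosh\tau\le\psi'(0)\le CT$; recall that $T\ge\ell$. The same holds on $\partial_2R$. Since $\tau$ is harmonic, the bound holds on $C_L$.

Each caustic has length $T$ and joins $\partial_1\Sigma$ to $\partial_2\Sigma$. It therefore meets $V$, at a point whose projection is within distance $T$ of $\obs_1$. So for $T\le T_0$ the corners of $\Omega$ stay in a compact subset of $\Sigma$, and the numbers $\vt_j^\pm$ are bounded. As $\vt$ is monotone on $\partial_jR$, both $\theta$ and $p=P_j(\theta)$ are bounded on $\partial C_L$, hence on $C_L$. Finally, by Stokes' formula,
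\[
\iint_R|\theta_w|^2\,da\,db=\iint_Rd\vt\wedge d\tau\le\max\tau\cdot\sum_{j=1,2}|\vt_j^+-\vt_j^-| .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:modulus}
The modulus satisfies
\[
\frac T{2c}\tanh^2\Big(\frac{\pi c}{8\max|p|}\Big)\le L\le\frac Tc .
\]
\end{lemma}

\begin{proof}
We have $\pi cL=\iint_R\beta_b=\iint_R\tanh^2\!\tau\,\alpha_a$. By the Cauchy--Schwarz inequality and~\eqref{eq:energy}, this is at most $(\pi L\cdot\pi cT)^{1/2}$. This gives the upper bound.

For the lower bound, consider $\theta_w=\tau_b-\ii\vt_b$ on $\partial R$. It is positive on $\partial^-R$ and negative on $\partial^+R$. Its imaginary part is positive inside $\partial_2R$ and negative inside $\partial_1R$. So $\theta_w$ has exactly one zero in $R$, and this zero is simple. In other words, $\tau$ has a single critical point in $R$, which is a non-degenerate saddle. Let $\tau_*>0$ be the critical value.

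Since $\tau_a=-\vt_b$, the gradient of $\tau$ points strictly outwards along the open vertical sides. Hence the two descending separatrices of the saddle end on the horizontal sides. The two ascending ones end on the vertical sides, because $\tau=0$ on the horizontal ones. The function $\vt$ is constant on the separatrices and injective on each side of $R$. Therefore each side receives exactly one of them.

The descending separatrices form a path from $\partial^-R$ to $\partial^+R$ along which $\int|d\theta|=2\tau_*$. The form $p\,d\theta$ is real on $\partial^\pm R$, so~\eqref{eq:flux} gives $\pi c\le2\tau_*\max|p|$.

The ascending separatrices form a path from $\partial_1R$ to $\partial_2R$ on which $\tau\ge\tau_*$. Consider the harmonic function $\tau-\tau_*b/\pi$ on the part of $R$ below this path. It is non-negative on the path and on $\partial^-R$. It has no minimum on the open vertical sides, where its outer normal derivative is positive. So it is non-negative. In the same way, $\tau\ge\tau_*(1-b/\pi)$ above the path. Thus $\tau\ge\tau_*/4$ for $\pi/4\le b\le3\pi/4$. On each horizontal segment $\int\alpha_a^2\,da\ge T^2/L$, and~\eqref{eq:energy} yields
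\[
\pi cT\ge\frac\pi2\,\tanh^2(\tau_*/4)\,\frac{T^2}L .\qedhere
\]
\end{proof}

\section{Extension of the Birkhoff coordinates to all actions}\label{sec:global}

\subsection{Deformation and compactness of annuli}

\begin{lemma}\label{lem:open}
Let $u_0$ be a positive annulus, of modulus $L_0$ and action $c_0$. It belongs to a family $u_c$ of positive annuli, parametrized by the action $c$ near $c_0$, with the following properties. The modulus is analytic in $c$, and $(c,w)\mapsto u_c(w)$ extends holomorphically to a neighborhood of $\{c_0\}\times C_{L_0}$. The family contains every annulus whose modulus is close to $L_0$ and whose boundary values are $H^1$-close to those of $u_0$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of sequences $v=(v_k)_{k\in\Z}$ in $\R^2$ with $\sum(1+k^2)|v_k|^2<\infty$. To $(v,L)\in\mathcal H\times(0,\infty)$ we associate
\[
u(w)=\sum_{k\le0}v_ke^{kw}+\sum_{k>0}v_ke^{k(w-L)} .
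\]
This parametrizes the holomorphic maps on $C_L$ that satisfy $u(\bar w)=\overline{u(w)}$ and have boundary values of Sobolev class $H^1$. Let $H$ be the real Banach algebra of complex $H^1$ functions on $\R/2\pi\Z$ with $f(-b)=\overline{f(b)}$. The components of the boundary values $(\theta_1,p_1)$ and $(\theta_2,p_2)$ of $u$ belong to $H$, and they depend analytically on $(v,L)$. Since $P_j$ is real analytic and commutes with complex conjugation, the map
\[
\mathcal E(v,L)=\Big(p_1-P_1(\theta_1),\ p_2-P_2(\theta_2),\ \frac1{2\pi\ii}\oint\theta\,dp\Big)\in H\times H\times\R
\]
is real analytic. Annuli of action $c$ are the solutions of $\mathcal E=(0,0,c)$. We claim that $D\mathcal E$ is invertible at $u=u_0$.

Since $u$ is holomorphic near $C_{L_0}$, we may describe a tangent vector by the pair $(\dot u,\dot L)$, where $\dot u$ is the variation of $u$ at fixed $w$. The variations of the two boundary values are $\dot u$ and $\dot u+\dot Lu_w$. The first two components of $D\mathcal E$ are their classes modulo $TY_1$ and $TY_2$. The third is $\frac1{2\pi\ii}\oint\omega(u_w,\dot u)\,dw$.

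The functions $\theta_w$ and $p_w$ have no common zero. So there is a holomorphic map $\nu$ from a neighborhood of $C_{L_0}$ to $\C^2$ such that $\omega(u_w,\nu)=1$. By averaging, we may assume that $\nu(\bar w)=\overline{\nu(w)}$. Write $\dot u=Xu_w+Z\nu$, with $X$ and $Z$ holomorphic. Along the $j$-th boundary circle, the plane $TY_j$ contains $\ii u_w$. By~\eqref{eq:omegaY}, the form $\omega$ is non-zero and purely imaginary on this plane. Hence $TY_j$ is spanned over $\R$ by $\ii u_w$ and $\nu+h_ju_w$, for a unique real function $h_j$, which is analytic and even in $b$. Inverting $D\mathcal E$ thus amounts to solving
\begin{gather*}
\Im Z=f_j\quad\text{on the $j$-th circle},\qquad \frac1{2\pi}\int_0^{2\pi}Z\,db=\dot c,\\
\Re X=g_1+h_1\Re Z\quad\text{on }\{a=0\},\qquad \Re X+\dot L=g_2+h_2\Re Z\quad\text{on }\{a=L_0\}.
\end{gather*}
Here $\dot c\in\R$, and $f_j,g_j$ are given real $H^1$ functions, with $f_j$ odd and $g_j$ even.

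For $k\ge1$ and real $A,B$, the function $Ae^{kw}+Be^{-kw}$ has imaginary part $(Ae^{ka}-Be^{-ka})\sin kb$ and real part $(Ae^{ka}+Be^{-ka})\cos kb$. Either of these can be prescribed at $a=0$ and $a=L_0$ in exactly one way, with bounds on the boundary values that are uniform in $k$. So the first line determines $Z$. The second line then determines $X$ and $\dot L$; its two mean values give $\dot L$ and the constant term of $X$. This proves the claim.

The analytic inverse function theorem gives the family and its local uniqueness. The map $c\mapsto(v,L)$ extends holomorphically to complex $c$. The identities $u_c(-\ii b)=\sigma_1u_c(\ii b)$ and $u_c(L-\ii b)=\sigma_2u_c(L+\ii b)$ hold for real $c$, hence for complex $c$. So~\eqref{eq:reflect} extends $u_c(w)$ across the boundary, holomorphically in $(c,w)$. In particular $\tau/\sin b$ is continuous in $(c,w)$, and $u_c$ is positive for real $c$ near $c_0$.
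\end{proof}

\begin{lemma}\label{lem:closed}
Let $u_k$ be centered positive annuli, with $T_k$ bounded and $c_k\to c_*\in(0,\infty)$. Then, along a subsequence, the moduli converge to some $L_*\in(0,\infty)$, and $u_k$ converges uniformly on a neighborhood of $C_{L_*}$ to a positive annulus.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:C0} and~\ref{lem:modulus}, the $u_k$ are uniformly bounded, and we may assume that $L_k\to L_*\in(0,\infty)$. Each $\sigma_j$ is holomorphic on a fixed neighborhood of the relevant compact part of $Y_j$. So a bound on the derivative gives, by~\eqref{eq:reflect}, a bounded extension to a neighborhood of definite size.

Suppose that $M_k=\max|u_k'|\to\infty$ along a subsequence. By Cauchy's estimate, the maximum is attained at distance $O(1/M_k)$ from a boundary point, say $\ii b_k$; the other boundary circle is treated in the same way. The maps $\zeta\mapsto u_k(\ii b_k+\zeta/M_k)$ have derivative at most $1$, so they extend to a uniform distance across $\ii\R$. A subsequence converges to a bounded, non-constant holomorphic map $(\theta,p)$ on $\{\Re\zeta\ge0\}$. We have $p=P_1(\theta)$ on $\ii\R$, and $\iint|\theta'|^2<\infty$ by Lemma~\ref{lem:C0}.

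The finiteness of this integral gives a sequence of radii, tending to infinity, for which $\int|d\theta|$ over the semicircle tends to $0$. Apply Stokes' formula on the corresponding half-discs to the form $(P_1(\theta)-p)\,d\theta$, which vanishes on $\ii\R$. By~\eqref{eq:omegaY} we get
\[
\iint r_1(\vt)\cosh\tau\,|\theta'|^2=0 .
\]
So $\theta$ is constant, and then $p$ is constant too. This is a contradiction.

Thus the derivatives are bounded, and a subsequence converges near $C_{L_*}$ to an annulus of action $c_*$. It remains to show that this annulus is positive. Its component $\theta$ is not constant, since $c_*\ne0$. In the limit we have $\tau\ge0$ on $R$, and the inner normal derivative of $\tau$ is $\le0$ on the vertical sides. By the maximum principle and Hopf's lemma, $\tau>0$ in the interior of $R$ and on the open vertical sides, and $\theta_w\ne0$ on the open horizontal sides.

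Suppose that $\theta_w$ vanishes at a corner, say at $w=0$. Then $\theta-\theta(0)\sim Aw^k$ with $A$ real and $k\ge2$. As $\tau\ge0$ on the quadrant, we must have $k=2$ and $A>0$. But then $\tau_a(\ii b)\sim2Ab>0$ for small $b>0$, which is a contradiction. The same argument applies at the other corners.
\end{proof}

\subsection{The global family}

\begin{theorem}\label{thm:global}
The functions $L$, $T$ and $\Phi$ of Section~\ref{sec:bnf} continue analytically along the half-line $c>0$, with $L>0$. The map $\Phi$ is holomorphic near $\{(c,w):c>0,\ w\in C_{L(c)}\}$ and satisfies $\Phi^*\omega=dw\wedge dc$. For each $c>0$, the map $\Phi(c,\cdot)$ is a centered positive annulus of action $c$, whose caustics have length $T(c)$. Its eikonal, as a function of $(c,w)$, satisfies
\begin{equation}\label{eq:HJ}
dS=e(\theta)\cdot dx+w\,dc .
\end{equation}
\end{theorem}

\begin{proof}
Let $(0,c_*)$ be the largest interval on which~\eqref{eq:Phi} continues as an analytic family of positive annuli of action $c$. These annuli are centered by Lemma~\ref{lem:embed}, and the identity $\Phi^*\omega=dw\wedge dc$ persists. The right side of~\eqref{eq:HJ} is equal to $d(x\cdot e(\theta))-(p\,d\theta-w\,dc)$, so it is closed. It agrees with $dS$ on each slice $c=\text{const}$, and both forms vanish along $w=0$. This proves~\eqref{eq:HJ} for $c<c_*$.

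Along $w=L(c)$ we have $e(\theta)\cdot dx=0$. So~\eqref{eq:HJ} shows that the length of the caustics has derivative $L(c)$. This length tends to $\ell$ as $c\to0$, by the definition of $S$. Hence it is the function $T(c)$.

Suppose that $c_*<\infty$. By Lemma~\ref{lem:modulus} we have $T'\le T/c$. So $T/c$ is non-increasing, and $T$ stays bounded as $c\to c_*$. By Lemma~\ref{lem:closed}, some sequence $\Phi(c_k,\cdot)$ with $c_k\to c_*$ converges to a positive annulus. By Lemma~\ref{lem:open}, this limit lies in an analytic family, which coincides with $\Phi$ near $c_k$ for $k$ large. This family continues $\Phi$ beyond $c_*$, a contradiction.
\end{proof}

The identities~\eqref{eq:reverse} persist for all $c>0$. So the pairs $(\obs_i,\obs_j)$ and $(\obs_j,\obs_i)$ have the same surface $\Sigma_{ij}$ and the same quadrilaterals, and as functions on this surface
\begin{equation}\label{eq:reverseS}
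S_{ji}=T_{ij}(c)+\ii\pi c-S_{ij},\qquad F_{ji}=1-F_{ij}.
\end{equation}

\subsection{The limit of large action}
Let $S_c=\alpha_c+\ii\beta_c\colon\Sigma\to\C$ be the eikonal of $\Phi(c,\cdot)$. We identify a point of $\partial_1\Sigma$ with its parameter $\vt$. By Lemma~\ref{lem:eikonal}(3), for $\vt_1^-(c)<\vt<\vt_1^+(c)$ there are unique numbers $b(c,\vt)\in(0,\pi)$ and $\tau(c,\vt)>0$ such that the point $\Phi(c,\ii b(c,\vt))$ has first coordinate $\vt+\ii\tau(c,\vt)$. They are analytic in $(c,\vt)$. Since $x$ is constant when $\vt$ is, formula~\eqref{eq:HJ} gives
\begin{equation}\label{eq:dbeta}
\partial_c\,\beta_c(\vt)=b(c,\vt).
\end{equation}
Finally, put $f(\vt)=\Im F(\vt)$. This is an analytic diffeomorphism of $\R$, with $f'=\rho_1|F'|>0$.

\begin{prop}\label{prop:limit}
As $c\to\infty$, we have $T(c)\to\infty$ and $\vt_1^\pm(c)\to\pm\infty$. Moreover
\[
\frac{S_c-\ii\beta_c(o)}{T(c)}\to F,\qquad \frac{\rho_1(\vt)\sinh\tau(c,\vt)}{T(c)}\to f'(\vt),
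\]
uniformly on compact subsets of $\Sigma$ and of $\R$ respectively.
\end{prop}

\begin{proof}
The function $T$ is increasing. If it were bounded, then $\pi c=\int_{\partial_1R}\rho_1\sinh\tau\,d\vt$ would be bounded too, by Lemma~\ref{lem:C0}. So $T\to\infty$.

By the same lemma, the functions $(S_c-\ii\beta_c(o))/T$ are uniformly Lipschitz on $\Sigma$. On $\Omega$ we have $\partial_{\bar z}S_c=\frac12e^{\ii\theta}$ with $\tau\ge0$, and outside $\Omega$ we have $|\nabla S_c|\le1$. Thus $|\partial_{\bar z}S_c|\le\frac12$ almost everywhere. Every limit of our functions is therefore holomorphic. Its real part takes values in $[0,1]$, and equals $0$ on $\partial_1\Sigma$ and $1$ on $\partial_2\Sigma$. A bounded harmonic function on a strip is determined by its boundary values. So, by Lemma~\ref{lem:strip}, the limit is $F$.

To obtain the convergence of the normal derivative, we use barriers. Write $F=s+\ii t$. Let $y$ range over a compact subset of $\partial_1\Sigma$, and let $t_0=t(y)$. On the box $\{0\le s\le\frac12,\ |t-t_0|\le1\}$ consider
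\[
h=(t-t_0)^2+2s(1-s),\qquad \psi_\pm=s\pm\epsilon h,\qquad 0<\epsilon<\tfrac14 .
\]
We have $\Delta h<0$ and $\partial_s\psi_\pm>\frac12$. Also $h\ge0$, and $h\ge\frac12$ on the three sides of the box other than $\{s=0\}$.

Let $c$ be large, depending on $\epsilon$ and on the compact set. By the first part, the inequalities $T\psi_-\le\alpha_c\le T\psi_+$ hold on the boundary of the box. Since $Q(T\psi_\pm)/T\to\Delta\psi_\pm$ uniformly, we have $Q(T\psi_+)<0<Q(T\psi_-)$. By Lemma~\ref{lem:comparison}, the inequalities hold in the whole box. All three functions vanish at $y$. Hence the normal difference quotients of $\alpha_c$ at $y$ have their limit points in the interval with endpoints $(1\pm2\epsilon)\,T\,|F'(y)|$.

If $y$ were not in the open side $\partial_1R$ of $\Omega$, these limit points would be at most $1$. So $y$ lies in this side, and $\vt_1^\pm\to\pm\infty$. The normal derivative of $\alpha_c$ at $y$ is then $\cosh\tau$, and the last assertion follows.
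\end{proof}

Let $\HH=\{\vt+\ii\tau:\tau>0\}$. It parametrizes one half of the surface $Y_1$.

\begin{corollary}\label{cor:Theta}
Let $\Theta(c,b)$ be the first coordinate of $\Phi(c,\ii b)$. Then $\Theta$ is a real analytic diffeomorphism from $(0,\infty)\times(0,\pi)$ onto $\HH$.
\end{corollary}

\begin{proof}
By~\eqref{eq:omegaY} and $\Phi^*\omega=dw\wedge dc$, we have
\[
\rho_1\cosh\tau\,(\vt_b\tau_c-\vt_c\tau_b)=1\qquad\text{on }\{a=0\}.
\]
So $\Theta$ is a local diffeomorphism, and $\tau(c,\vt)$ is strictly increasing in $c$ for fixed $\vt$. At $b=0$ and $b=\pi$, the same identity shows that $\vt_1^-$ is strictly decreasing and that $\vt_1^+$ is strictly increasing. As $c\to0$, the annulus shrinks to the line of the orbit $(12)$. By Proposition~\ref{prop:limit}, for each $\vt$ the function $c\mapsto\tau(c,\vt)$ is therefore defined on a half-line, and it increases from $0$ to $\infty$ there.
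\end{proof}

\section{Continuation of the gluing functions}\label{sec:gluing}

Proposition~\ref{prop:local} compares the gluing of two Birkhoff charts near a real heteroclinic point. We now carry this information through the real phase space to the axis $\{\vp=0\}$, and from there to $Y_1$.

\subsection{Real invariant curves}
We still consider a single pair. Let $\chi=\Lambda_1^{-1}\circ\Phi$. This map is a local biholomorphism near $\{c>0,\ a=0\}$, and
\[
\chi(c,-w)=\mathcal I\chi(c,w),\qquad \chi(c,\ii b)=\big(\Re\Theta(c,b),\ \ii\Im\Theta(c,b)\big).
\]
It is real for $b=b^\pm$, where $b^-=0$ and $b^+=\pi$. The next lemma says that the two real curves obtained in this way extend all the way to the tangential collisions.

\begin{lemma}\label{lem:curves}
There are real analytic functions $g^\pm$ and $A^\pm$ on $(0,\infty)\times(-\frac\pi2,\frac\pi2)$ with the following properties.
\begin{enumerate}
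\item $A^\pm$ is odd in $\vp$, and $\mp\partial_\vp A^\pm>0$. The curve $A^\pm(c,\vp)\mapsto(g^\pm(c,\vp),\vp)$ is the analytic continuation of the curve $a\mapsto\chi(c,a+\ii b^\pm)$ from $a=0$.
\item $g^\pm$ is even in $\vp$, and $g^\pm(c,0)=\vt_1^\pm(c)$. We have $\pm\partial_cg^\pm>0$ everywhere, and $\pm\partial_\vp g^\pm>0$ for $\vp>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $b^+$; the other case only differs by signs. Fix $c$ and write $u(a)=(\theta(a),p(a))=\Phi(c,a+\ii\pi)$. For $a\in[0,L]$ these are the tangent lines of the upper caustic.

Consider the pairs of intervals $J_1=(-k_1,k_1)$ and $J_2=(L-k_2,L+k_2)$, with $k_1\le k_2+L$ and $k_2\le k_1+L$, that have the following property: $u$ extends analytically to $J=J_1\cup[0,L]\cup J_2$, and $u(a)$ crosses the interior of $\obs_j$ for $a\in J_j$. Small intervals have this property. Taking unions, we get a largest pair. On $J_j$ write $u=\Lambda_j(\vt_j,\vp_j)$. By~\eqref{eq:reflect}, $\vt_j$ is even and $\vp_j$ is odd about the midpoint of $J_j$. Using~\eqref{eq:Lambda}, put
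\[
y_j=r_j\cos\vp_j\,\vt_j'=p'+\big(\gamma_j(\vt_j)\cdot e(\theta)\big)\,\theta' .
\]
On $J_1\cap J_2$ we have $y_2=y_1+D\theta'$, where $D=(\gamma_2(\vt_2)-\gamma_1(\vt_1))\cdot e(\theta)\ne0$. We claim that
\begin{equation}\label{eq:signs}
\theta'<0\ \text{ on }J,\qquad y_1>0\ \text{ on }J_1\cap\{a>0\},\qquad y_2<0\ \text{ on }J_2\cap\{a<L\}.
\end{equation}

First let $a\in[0,L]$. Then $\theta'<0$ by Lemma~\ref{lem:eikonal}(4). Put $t_j=(x-\gamma_j(\vt_j))\cdot e(\theta)$, where $x$ is the point of the caustic. We have $y_j=-t_j\theta'$ and $t_j'=\alpha_a-y_j\tan\vp_j$. So $t_j'>0$ at every zero of $t_j$, and $t_j$ has at most one zero in $J_j\cap[0,L]$. Since $t_1(0)=0=t_2(L)$, we obtain~\eqref{eq:signs} on $[0,L]$. We also obtain $D=t_1-t_2>0$ there. The interval $J_1\cap J_2$ meets $[0,L]$ unless it is empty, so $D>0$ on all of it.

We continue by induction, in steps of length $L$ in the distance to $[0,L]$. Let $a\in J$ with $a>L$. Then $a\in J_2$, and~\eqref{eq:signs} is known at $\hat a=2L-a$. In particular $\vt_2'(\hat a)>0$, because $r_2<0$. By parity,
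\[
\theta'(a)=\theta'(\hat a)-2\vt_2'(\hat a)<0,\qquad y_2(a)=-y_2(\hat a)>0.
\]
If $a\in J_1$, it follows that $y_1=y_2-D\theta'>0$ at $a$. The case $a<0$ is symmetric. This proves~\eqref{eq:signs}. As a consequence, $\vp_j'<0$ on $J_j$.

Next we show that $|\vp_1|\to\pi/2$ at the ends of $J_1$. The numbers $k_j$ are finite. Otherwise every line $u(a)$ would carry a trajectory that alternates between $\obs_1$ and $\obs_2$ for all times, which contradicts (P1) and $\theta'<0$. Suppose that $k_1<k_2+L$. Then $u$ is analytic at $k_1$. If $u(k_1)$ crossed the interior of $\obs_1$, the formula $u(-a)=\sigma_1u(a)$ would let us enlarge $J_1$. So $|\vp_1|\to\pi/2$ in this case.

Suppose now that $k_1=k_2+L$. Then $J_2\subset J_1$, and the previous argument gives $|\vp_2|\to\pi/2$ at the ends of $J_2$. At these two ends, the lines $u(a)$ converge to one tangent line of $\obs_2$, with opposite directions. As $D>0$, this line meets $\obs_1$ on both sides of its point of tangency. This is impossible, since $\obs_1$ is convex and disjoint from $\obs_2$.

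Thus $\vp_1\colon J_1\to(-\frac\pi2,\frac\pi2)$ is a decreasing diffeomorphism. Let $A^+(c,\cdot)$ be its inverse, and let $g^+=\vt_1\circ A^+$. On a compact part of $J_1$, the curve $u$ is obtained from $\Phi$ by finitely many non-tangential reflections. So the construction is analytic in $c$, and the identity $\Phi^*\omega=da\wedge dc$ persists. It gives $\partial_cg^+=-1/(\rho_1\cos\vp_1\,\vp_1')>0$. The sign of $\partial_\vp g^+$ follows from~\eqref{eq:signs}.
\end{proof}

\subsection{Comparison of two tables}
We return to the setting of Section~\ref{sec:mls}, with the lifts $\vt_{ij}$ chosen there.

\begin{prop}\label{prop:Psi}
Suppose that $\dom,\wt\dom\in\billiards(3)$ satisfy~\eqref{eq:hyp}. Then $T_{ij}=\wt T_{ij}$ on $[0,\infty)$ for all $i\ne j$. Moreover, for each $i$, the diffeomorphism
\[
\Psi_i:=\wt\Theta_{ij}\circ\Theta_{ij}^{-1}\colon\HH\to\HH
\]
does not depend on $j\ne i$.
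\end{prop}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:local} and Theorem~\ref{thm:global}. For the second, we may take $i=1$. Put
\[
h(c_2,c_3,\vp)=g_{12}^+(c_2,\vp)-g_{13}^-(c_3,\vp).
\]
By Lemma~\ref{lem:curves}, $h$ is even in $\vp$, strictly increasing in $c_2$, $c_3$ and $|\vp|$, and $\partial_\vp h\ne0$ for $\vp\ne0$.

For small $c$, consider the curve $a\mapsto\mathcal C_2(-\sqrt c\,e^a,-\sqrt c\,e^{-a})$, for $a\ge0$, as long as its argument stays in $U_2$. It continues $a\mapsto\chi_{12}(c,a+\ii\pi)$, so it is a part of the parametrized curve of Lemma~\ref{lem:curves}. As $c\to0$ it converges to the stable arc through $z_*$. Hence $g_{12}^+(c,\vp_*)\to\vt_*$, and in the same way $g_{13}^-(c,\vp_*)\to\vt_*$. By monotonicity, $h(c_2,c_3,\vp_*)>0$ for all $c_2,c_3>0$.

Let
\[
W=\{(c_2,c_3)\in(0,\infty)^2: h(c_2,c_3,0)<0\}.
\]
On $W$ the function $h$ has a unique negative zero $\vp(c_2,c_3)$, and it is analytic. Put
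\[
a_2=A_{12}^+\big(c_2,\vp(c_2,c_3)\big),\qquad a_3=A_{13}^-\big(c_3,-\vp(c_2,c_3)\big).
\]
These functions are positive and analytic on $W$. By the previous paragraph, for small $c_2,c_3$ they are the gluing functions~\eqref{eq:aj}. The open sets $W$ and $\wt W$ are stable under decreasing either coordinate, so $W\cap\wt W$ is connected. By Proposition~\ref{prop:local}, we get $a_j=\wt a_j$ on $W\cap\wt W$.

The function $c\mapsto h(c,c,0)$ increases from $\vt_{12}-\vt_{13}<0$ to $+\infty$. So the diagonal leaves $W$ at a point $(c^0,c^0)$, and it leaves $\wt W$ at a point $(\wt c^{\,0},\wt c^{\,0})$. As $(c_2,c_3)\in W$ tends to $(c^0,c^0)$, we have $\vp\to0$ and $a_j\to0$. Since $\wt a_j$ is positive on $\wt W$, this rules out $c^0<\wt c^{\,0}$. By symmetry, $c^0=\wt c^{\,0}$.

We have $\chi_{12}(c^0,\ii\pi)=\chi_{13}(c^0,0)$. Let $G=\chi_{13}^{-1}\circ\chi_{12}$ be the corresponding holomorphic germ at $(c^0,\ii\pi)$, and define $\wt G$ in the same way. For $c_2,c_3$ slightly smaller than $c^0$,
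\[
G(c_2,a_2+\ii\pi)=(c_3,-a_3)=\wt G(c_2,a_2+\ii\pi).
\]
The first equality shows that $(c_2,c_3)\mapsto(c_2,a_2)$ is injective there, so its image is open in $\R^2$. Hence $G=\wt G$.

Restrict this identity to real $c$ and imaginary $w$. We find that the real analytic maps $\Theta_{13}^{-1}\circ\Theta_{12}$ and $\wt\Theta_{13}^{-1}\circ\wt\Theta_{12}$ agree near $(c^0,\pi)$. By Corollary~\ref{cor:Theta}, both are defined on the connected set $(0,\infty)\times(0,\pi)$. So they agree everywhere, which is the assertion.
\end{proof}

\section{Recovering the table}\label{sec:geom}

Throughout this section, $\dom,\wt\dom\in\billiards(3)$ are oriented as in Section~\ref{sec:mls} and satisfy~\eqref{eq:hyp}. Let $\partial_i\Sigma_{ij}$ be the boundary curve of $\Sigma_{ij}$ that lies over $\partial\obs_i$. We parametrize it through $\Upsilon_i$, in such a way that the segment through $o$ over the orbit $(ij)$ ends at $\vt_{ij}$. Recall that $F_{ij}=\ii f_{ij}$ on this curve.

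\subsection{Three conformal maps}

\begin{lemma}\label{lem:ratio}
For any table and any distinct $i,j,k$, the function $f_{ik}'/f_{ij}'$ is not constant.
\end{lemma}

\begin{proof}
Suppose that $f_{ik}'=\kappa f_{ij}'$. Then, in the coordinate $\Pi$, the harmonic functions $\Re F_{ik}$ and $\kappa\Re F_{ij}$ have the same germ at each boundary point $\vt$. Continue them from $\vt_{ik}$ along the orbit $(ik)$. This segment misses $\obs_j$, so its lift to $\Sigma_{ij}$ ends at an interior point, where $\Re F_{ij}<1$. Its lift to $\Sigma_{ik}$ ends at a point where $\Re F_{ik}=1$. Hence $\kappa>1$. Exchanging $j$ and $k$, we get $\kappa<1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:phi}
For every $i$ and every $\vt\in\R$, the limit $\phi_i(\vt)=\lim_{\tau\to\infty}\Re\Psi_i(\vt+\ii\tau)$ exists in $[-\infty,+\infty]$.
\end{lemma}

\begin{proof}
Let $j,k$ be the other two indices. Let $c_j$ and $c_k$ be the first coordinates of $\Theta_{ij}^{-1}(\vt+\ii\tau)$ and $\Theta_{ik}^{-1}(\vt+\ii\tau)$. By Lemma~\ref{lem:C0}, they tend to infinity with $\tau$. Proposition~\ref{prop:limit} gives
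\[
\frac{T_{ij}(c_j)}{T_{ik}(c_k)}\longrightarrow\frac{f_{ik}'(\vt)}{f_{ij}'(\vt)} .
\]
By Proposition~\ref{prop:Psi}, the point $\Psi_i(\vt+\ii\tau)$ has the same actions $c_j,c_k$ in the second table, and the functions $T$ are the same. We apply Proposition~\ref{prop:limit} to that table. It shows that $\wt f_{ik}'/\wt f_{ij}'$ takes the above value at every finite limit point of $\Re\Psi_i(\vt+\ii\tau)$. The limit points form an interval of $[-\infty,+\infty]$. By Lemma~\ref{lem:ratio} and analyticity, this interval is a single point.
\end{proof}

\begin{prop}\label{prop:conformal}
Each $\phi_i$ is a diffeomorphism of $\R$. For each pair $\{i,j\}$ there is a conformal diffeomorphism $\phi_{ij}\colon\Sigma_{ij}\to\wt\Sigma_{ij}$ that induces $\phi_i$ on $\partial_i\Sigma_{ij}$ and $\phi_j$ on $\partial_j\Sigma_{ij}$.
\end{prop}

\begin{proof}
Fix an ordered pair $(i,j)$, and omit the indices $ij$ for the moment. Put
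\[
\delta(c)=\frac{\beta_c(o)-\wt\beta_c(\wt o)}{T(c)} .
\]
Let $\vt\in\R$, and let $t<\phi_i(\vt)$ be a real number. The map $\Psi_i$ sends $\vt+\ii\tau(c,\vt)$ to $\wt\Theta(c,b(c,\vt))$. For large $c$, the real part of this point exceeds $t$. As $\wt b(c,\cdot)$ is increasing, this means that $b(c,\vt)>\wt b(c,t)$. By~\eqref{eq:dbeta}, the function $c\mapsto\beta_c(\vt)-\wt\beta_c(t)$ is eventually increasing, and so it is bounded from below. Dividing by $T(c)$ and using Proposition~\ref{prop:limit}, we get
\[
\liminf_{c\to\infty}\delta(c)\ge\wt f(t)-f(\vt).
\]
In the same way, $\limsup\delta(c)\le\wt f(t)-f(\vt)$ for every real $t>\phi_i(\vt)$. Hence $\delta$ has a limit $d_{ij}\in[-\infty,+\infty]$. With the convention $\wt f_{ij}(\pm\infty)=\pm\infty$, we have
\begin{equation}\label{eq:drift}
\wt f_{ij}(\phi_i(\vt))=f_{ij}(\vt)+d_{ij}\qquad\text{for all }\vt\in\R.
\end{equation}
Moreover $d_{ji}=-d_{ij}$, by~\eqref{eq:reverseS}.

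We claim that these numbers are finite. By~\eqref{eq:drift}, if $d_{ij}=\pm\infty$, then $\phi_i\equiv\pm\infty$, and so $d_{ik}=d_{ij}$. If $d_{12}$ were infinite, we would therefore get
\[
d_{12}=d_{13}=-d_{31}=-d_{32}=d_{23}=d_{21}=-d_{12},
\]
which is absurd. The other pairs are treated in the same way.

Now put $\phi_{ij}=\wt F_{ij}^{-1}\circ(F_{ij}+\ii d_{ij})$. By~\eqref{eq:reverseS} we have $\phi_{ji}=\phi_{ij}$, and the boundary values are given by~\eqref{eq:drift}.
\end{proof}

\subsection{Proof of the Main Theorem}
By Remark~\ref{rem:three}, we may assume that $m=3$. For each $i$ and each $\vt\in\R$, let $g_{i,\vt}$ be the holomorphic germ at $\Upsilon_i(\vt)\in\C$ such that
\[
g_{i,\vt}(\Upsilon_i(t))=\wt\Upsilon_i(\phi_i(t))\qquad\text{for }t\text{ near }\vt .
\]
By Proposition~\ref{prop:conformal}, for \emph{both} indices $j\ne i$, this is the germ of the holomorphic function $\wt\Pi\circ\phi_{ij}\colon\Sigma_{ij}\to\C$ at the point $\vt$ of $\partial_i\Sigma_{ij}$. By the lifting property of Subsection~\ref{sec:Sigma}, it can be continued along every path that leaves $\Upsilon_i(\vt)$ and then avoids $\obs_i\cup\obs_j$. Its continuation along $\partial\obs_i$ gives the germs $g_{i,t}$. The continuation of $g_{i,\vt_{ij}}$ along the orbit $(ij)$ is $g_{j,\vt_{ji}}$.

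We first extend $g:=g_{1,\vt_{12}}$ over the obstacle $\obs_1$. The germ $g$ is the continuation of $g_{2,\vt_{21}}$ along the orbit $(21)$. The latter germ can be continued along all paths that avoid $\obs_2\cup\obs_3$ after their initial point, and the orbit $(21)$ is one of them. So $g$ extends to a holomorphic function on a convex neighborhood of $\obs_1$ that is disjoint from $\obs_2\cup\obs_3$. The germ of this function at $\Upsilon_1(\vt)$ is $g_{1,\vt}$, for every $\vt\in\R$.

We then extend $g$ to the exterior of $\obs_1$. No line meets the three obstacles, so each outer normal half-line of $\obs_1$ misses at least one of $\obs_2$ and $\obs_3$. Therefore $g$ can be continued along each of these half-lines. Since they foliate the exterior of $\obs_1$, we obtain an entire function $g$. By continuation along the orbits $(12)$ and $(13)$ and along the boundaries, it satisfies
\[
g\circ\Upsilon_i=\wt\Upsilon_i\circ\phi_i,\qquad i=1,2,3 .
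\]

The same construction, applied to the maps $\phi_{ij}^{-1}$, gives an entire function $\wt g$. The composition $\wt g\circ g$ is the identity on $\partial\obs_1$, and hence on $\C$. So $g$ is an injective entire function, that is, a similarity. It maps $\obs_i$ onto $\wt\obs_i$ for each $i$. Finally, by Proposition~\ref{prop:local},
\[
\operatorname{dist}(\obs_1,\obs_2)=T_{12}(0)=\wt T_{12}(0)=\operatorname{dist}(\wt\obs_1,\wt\obs_2).
\]
Therefore $g$ is an isometry. \qed

\section{Conclusions and further questions}

We have shown that the Marked Length Spectrum is a complete isometry invariant of analytic open dispersing billiards without eclipse. Along the way, Theorem~\ref{thm:global} shows that the Birkhoff Normal Form of the period two orbit between any two obstacles continues analytically to all positive values of the action. Some natural problems are not settled by our argument. The first one is~\cite[Question 3]{DKL}.

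\begin{question}
Does the unmarked Length Spectrum determine a table of $\billiards(m)$?
\end{question}

We only obtain that there are no non-trivial continuous isospectral deformations.

\begin{question}
For $C^\infty$ obstacles, does the Marked Length Spectrum determine, up to isometry, the set of boundary points visited by trapped orbits?
\end{question}

The spectrum enters our proof through germs at zero action, and the geometry is read at infinite action. Analyticity is the only link between the two, so the smooth case needs another idea.

\begin{question}
Does the Main Theorem hold for convex analytic obstacles in $\R^d$, with $d\ge3$?
\end{question}

\end{document}
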